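\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\q}{\mathfrak q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Three-body dispersive estimates]{Dispersive estimates for three-body Schr\"odinger operators in the presence of zero energy resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

After removal of the centre of mass, three identical particles in $\R^3$ with a real, even pair potential $V$ are described by
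\[
H=-\Delta+\sum_{\alpha=1}^3V(x_\alpha)\qquad\text{on }L^2(\R^6).
\]
Here $X=(x,y)\in\R^3\times\R^3$, and $(x_\alpha,y_\alpha)$ is obtained from $(x,y)$ by the planar rotation through $2\pi\alpha/3$. A function is \emph{bosonic} if it is invariant under these rotations and under $(x,y)\mapsto(-x,y)$. We write $P$ for the projection onto bosonic functions and $P_{ac}$ for the projection onto the bosonic absolutely continuous subspace. For the potentials considered here, $P_{ac}=\one_{(0,\infty)}(H)P$ by \cite{FH,PSS}.

The pair operator $h=-\Delta+V$ on $L^2(\R^3)$ is well understood. If zero energy is regular, the continuous part of its evolution decays like $t^{-3/2}$ from $L^1$ to $L^\infty$, see \cite{JSS,GS,BG}. A resonance, that is, a solution of $h\phi=0$ which lies in $\la x\ra^{\sigma}L^2$ for all $\sigma>\frac12$ but not in $L^2$, slows the decay to $t^{-1/2}$. Jensen and Kato \cite{JK} proved this in weighted spaces. Erdo\u{g}an and Schlag \cite{ES} and Yajima \cite{Yaj} proved it from $L^1$ to $L^\infty$, with a leading term of rank one when zero is not also an eigenvalue. Beceanu \cite{Be} weakened the decay required of $V$.

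This paper determines the effect of the same resonance on three particles. If $h\ge0$ is resonant, then $H$ has infinitely many negative eigenvalues accumulating at zero. This is the Efimov effect \cite{Ef,Yaf,So,Ta}. Thus the threshold is not an isolated singularity of the resolvent, and the expansions of \cite{JK,ES} have no counterpart. Moreover, the potential of $H$ does not decay at infinity. Decay estimates for many-body operators are known in weighted spaces away from thresholds \cite{JMP,HSS} and at two-cluster thresholds \cite{SW}, and smoothing and Strichartz estimates are known for weak coupling \cite{IO,Ho}. We know of no earlier $L^1\to L^\infty$ estimate in the Efimov case.

Let $s_0=1.00624\ldots$ be the positive root of $s\cosh\frac{\pi s}2=\frac8{\sqrt3}\sinh\frac{\pi s}6$, and put
\[
F(t)=\frac1{i\pi s_0}\sum_{k\in\Z}e^{\pi s_0(k/2-|k|)}\,\Gamma(1+iks_0)\,t^{-iks_0}.
\]
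This is a nonconstant periodic function of $\log t$.

\begin{theorem}\label{T:main}
Let $V\in C_c^\infty(\R^3)$ be real and even. Assume that $h\ge0$ and that $h$ has a resonance at zero energy. Then there are $\delta,\kappa>0$ and a bounded, real, bosonic solution $\Psi\ne0$ of $H\Psi=0$ such that
\[
\bigl\|e^{-itH}P_{ac}-t^{-1}F(\kappa^2t)\,\Psi\otimes\Psi\bigr\|_{1\to\infty}\le Ct^{-1-\delta},\qquad t\ge1 .
\]
\end{theorem}

There is no energy cutoff and no spectral assumption on $H$ itself. In particular, zero may be an eigenvalue of $H$. In contrast with the one-particle case, this does not add to the leading term. The function $\Psi$ and the number $\kappa$ are described in Lemma~\ref{L:zero}.

\begin{cor}\label{C:main}
Under the same assumptions, $\|e^{-itH}P_{ac}\|_{1\to\infty}\lesssim|t|^{-3}+|t|^{-1}$ for all $t\neq0$, and this norm is comparable to $|t|^{-1}$ for large $|t|$. The operators $t\,e^{-itH}P_{ac}$ have no weak limit as $t\to\infty$.
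\end{cor}

For comparison, the free rate is $t^{-3}$, and a single resonant pair gives $t^{-2}$. Every term of the multiple scattering series also decays like $t^{-2}$, up to logarithms (Lemma~\ref{L:gauss}). So the rate $t^{-1}$ is not visible at any finite order.

The estimate of \cite{ES} is the main two-body input. Several other ideas are borrowed. The angular function $\Phi$ below and the reduction to Bessel's equation come from the zero-range theory of Minlos and Faddeev \cite{MF} and Efimov \cite{Ef}; see also \cite{FFT}. We use a ground state representation as in \cite{AHS}, weighted spaces on a cylinder as in \cite{Ko}, and a vector field of the type introduced by Graf \cite{Gr}. The multiple scattering series is Faddeev's \cite{Fa}, and short times are handled through $\hat V\in L^1$ as in \cite{JSS}. We have not tried to optimize $\delta$ or the class of potentials, and we do not treat unequal masses.

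\section{The bosonic case}

We rescale so that $V$ is supported in the unit ball. Put $\rho=|X|$, $\tau=\log\rho$, $\omega=X/\rho$, $d=\min_\alpha|x_\alpha|$ and $\Sigma=\{d=0\}$. For $\beta\ne\alpha$,
\begin{equation}\label{rot}
x_\beta=-\tfrac12x_\alpha\pm\tfrac{\sqrt3}2y_\alpha,\qquad y_\beta=\mp\tfrac{\sqrt3}2x_\alpha-\tfrac12y_\alpha ,
\end{equation}
and $|x_\beta|\ge\rho/2$ whenever $|x_\alpha|=d$. Let $V_\alpha=V(x_\alpha)$ and $H_\alpha=-\Delta+V_\alpha\ge0$. When one pair is fixed, we write $(x,y)$ for $(x_\alpha,y_\alpha)$. Unmarked norms are $L^2$ norms or operator norms on $L^2$, and $(f,g)=\int fg$. The exponent $\delta>0$ may decrease from line to line, and $N$ is arbitrary.

We first collect the two-body facts. A resonance function or zero eigenfunction of $h$ minimizes a nonnegative form on $\dot H^1$, so it is a multiple of a single positive function $\phi$. Hence $\phi$ is even and zero is not an eigenvalue. We normalize $\phi$ so that $|x|\phi(x)-1$ is a symbol of order $-1$ at infinity. Theorem~1 of \cite{ES}, with the formula given there for the rank one term, yields
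\begin{equation}\label{ES}
|e^{-ith}(x,x')|\lesssim|t|^{-1/2}\la x\ra^{-1}\la x'\ra^{-1}+|t|^{-3/2}.
\end{equation}
Let $\eta\in C_c^\infty(\R^3)$. By \cite{JK},
\begin{equation}\label{JK}
\|\eta(h-k^2)^{-1}\eta\|\lesssim1+|k|^{-1},\qquad\im k>0,
\end{equation}
and $\partial_E^j\,\eta(h-E\mp i0)^{-1}\eta=O(E^{-(j+1)/2})$ for $E\ge1$. Integrating by parts at high energies and using \eqref{ES} at low energies, we get $\|\eta h^je^{-ith}\eta\|\lesssim t^{-1/2}$ for $t\ge1$ and all $j$. By elliptic regularity,
\begin{equation}\label{smooth}
\|V(x)e^{-ith}(x,x')V(x')\|_{C^j(\R^6)}\lesssim_j t^{-1/2},\qquad t\ge1 .
\end{equation}

Choose a real $\chi\in C_c^\infty((\frac14,4))$ with $\sum_{L\in2^\Z}\chi(L^2\lambda)=1$ for $\lambda>0$. Put
\[
U_L(t)=e^{-itH}\chi(L^2H)P
\]
and
\begin{equation}\label{m}
m(\lambda)=\frac1{\pi s_0}\,\frac{\sinh\pi s_0}{\cosh\pi s_0-\cos(s_0\log(\lambda/\kappa^2))}=\frac1{\pi s_0}\sum_{k\in\Z}e^{-\pi s_0|k|}\Bigl(\frac\lambda{\kappa^2}\Bigr)^{iks_0}.
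\end{equation}
Theorem~\ref{T:main} will follow from three estimates, one for each range of energies.

\begin{prop}\label{P:low}
There are $\delta,M>0$ such that for large $L$ and all $t$,
\[
\Bigl\|U_L(t)-\int e^{-it\lambda}\chi(L^2\lambda)m(\lambda)\,d\lambda\ \Psi\otimes\Psi\Bigr\|_{1\to\infty}\lesssim L^{-2-\delta}\la t/L^2\ra^M .
\]
\end{prop}

\begin{prop}\label{P:mid}
For each $\eps\in(0,1)$ there are $\eps',\delta>0$ such that $\|U_L(t)\|_{1\to\infty}\lesssim t^{-1-\delta}$ whenever $t$ is large and $\frac12t^{-\eps'}\le L^2\le2t^{1-\eps}$.
\end{prop}

\begin{prop}\label{P:high}
Let $\eps>0$ and $\Lambda=t^\eps$. Let $\psi$ satisfy $\hat\psi\in C_c^\infty((-1,1))$ and $1-\psi(\lambda)=O(|\lambda|^M)$ at $\lambda=0$, with $M$ large in terms of $\eps$. Then $\|e^{-itH}(1-\psi(H/\Lambda))\|_{1\to\infty}\lesssim t^{-3/2}$ for $t\ge2$.
\end{prop}

\subsection{Solutions at zero energy}

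Write $|x_\alpha|=\rho\sin\theta_\alpha$ with $0\le\theta_\alpha\le\pi/2$. Let $Y_\ell$ be a real spherical harmonic of degree $\ell$ on $S^2$, and let $u$ solve
\[
-u''+\frac{\ell(\ell+1)}{\cos^2\theta}u=\mu u,\qquad u\sim\cos^{\ell+1}\theta\quad\text{as }\theta\to\tfrac\pi2 .
\]
The bosonic function $Z=\sum_\alpha u(\theta_\alpha)Y_\ell(y_\alpha/|y_\alpha|)/\sin2\theta_\alpha$ satisfies $(-\Delta_{S^5}+4)Z=\mu Z$ off $\Sigma$. By \eqref{rot}, as $\theta=\theta_\alpha\to0$,
\begin{equation}\label{BP}
\begin{split}
2\theta Z&=\bigl(u(0)+D_\ell(\mu)\theta\bigr)Y_\ell+O(\theta^2),\\
D_\ell(\mu)&:=u'(0)+(-1)^\ell\tfrac8{\sqrt3}u(\tfrac\pi3).
\end{split}
\end{equation}

\begin{lemma}\label{L:D}
We have $D_0(-s_0^2)=0$. Moreover, $D_\ell(\mu)\ne0$ for all $\ell\ge0$ and $-s_0^2<\mu\le4$.
\end{lemma}

\begin{proof}
For $\ell=0$ we have $D_0(s^2)=-\cos\frac{\pi s}2+\frac8{\sqrt3}s^{-1}\sin\frac{\pi s}6$. For $0\le s\le2$ the second term is at least $2$. For $s=i\sigma$, note that $\sigma\cosh\frac{\pi\sigma}2/\sinh\frac{\pi\sigma}6$ is strictly increasing and equals $8/\sqrt3$ at $\sigma=s_0$.

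Let $\ell\ge1$. The function $u_0=\cos^{\ell+1}\theta$ solves the equation with $(\ell+1)^2\ge\mu$ in place of $\mu$. Hence $(u_0^2(u/u_0)')'\ge0$ as long as $u>0$. Integrating from $\pi/2$, we see that $u/u_0$ is positive and nonincreasing. Thus $u'\le0$ and $u(0)\ge2^{\ell+1}u(\pi/3)>0$, which gives $D_\ell<0$ for odd $\ell$. For even $\ell$ we also have $u''\ge2u$. Then $u'^2-2u^2$ is nonincreasing and vanishes at $\pi/2$. So $-u'(0)\ge\sqrt2u(0)\ge8\sqrt2u(\pi/3)$, and again $D_\ell<0$.
\end{proof}

Let $\Phi>0$ be the function $Z$ with $\ell=0$ and $\mu=-s_0^2$, normalized in $L^2(S^5)$, and let $J_0=\rho^{-2}\Phi$. Then $-\Delta J_0=-s_0^2\rho^{-2}J_0$ off $\Sigma$. The three cones $\theta_\alpha<\pi/6$ are disjoint. In each of them, $G=|x|J_0$ has the form $G_1(|x|^2,y)+|x|G_2(x,y)$ with smooth $G_j$. The identity $D_0(-s_0^2)=0$ says that $G_2(0,y)=0$. Hence $G$ is locally $C^{1,1}$, and $|\nabla_xG|\lesssim|x|\rho^{-2}G$.

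Let $0\le\eta\le1$ be smooth, equal to $1$ on $[0,\pi/12]$ and supported in $[0,\pi/6)$. For $\rho\ge1$ put
\[
J=J_0\prod_\alpha\bigl[1+\eta(\theta_\alpha)\bigl(|x_\alpha|\phi(x_\alpha)-1\bigr)\bigr],
\]
and extend $J$ to a positive bosonic $C^{1,1}$ function on $\R^6$. Then $J\asymp\la\rho\ra^{-1}\la d\ra^{-1}$. For $\rho\ge1$ define $W$ and $b$ by $HJ=(-s_0^2\rho^{-2}+W)J$ and $b=\partial_\tau\log(\rho^4J^2)$. We have
\begin{equation}\label{Wb}
\rho^2|W|+|b|\lesssim\la d\ra^{-1}.
\end{equation}
Indeed, where $\theta_\alpha\le\pi/12$ we have $J=\phi G$, and
\[
W=-2\Bigl(\frac{\nabla\phi}\phi+\frac x{|x|^2}\Bigr)\cdot\frac{\nabla_xG}G+\sum_{\beta\ne\alpha}V_\beta,\qquad b=2x\cdot\Bigl(\frac{\nabla\phi}\phi+\frac x{|x|^2}\Bigr).
\]
The bracket is $O(|x|^{-1}\la x\ra^{-1})$. Elsewhere $J/J_0-1$ is a symbol of order $-1$. For a function $f(\tau)$ supported in $\tau\ge0$,
\begin{equation}\label{radial}
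H(Jf)=J\rho^{-2}\bigl(-f''-bf'-s_0^2f+\rho^2Wf\bigr).
\end{equation}

On $S^5$ define the measures $d\nu_\tau=\rho^4J^2d\omega$ and $d\nu_\infty=\Phi^2d\omega$. Then $J^2dX=e^{2\tau}d\nu_\tau d\tau$ and $\nu_\tau(S^5)=1+O(e^{-\tau/2})$. Let $H^1(\nu_\tau)$ consist of the bosonic $g\in H^1_{loc}(S^5\setminus\Sigma)$ with $g,\nabla_\omega g\in L^2(\nu_\tau)$. Near a collision plane we have $d\nu_\tau\asymp\min(1,\rho\theta)^2d\theta\,d\hat x\,d\hat y$, where $\hat x=x/|x|$ and $\hat y=y/|y|$. The one-dimensional Sobolev inequality on $\theta\ge1/\rho$ and Hardy's inequality on $\theta\le1/\rho$ give
\begin{equation}\label{trace0}
\int_{\theta_\alpha\le\theta_0}|g|^2d\nu_\tau\lesssim\theta_0\|g\|^2_{H^1(\nu_\tau)},\qquad e^{-\tau}\le\theta_0,\quad\tau\le\infty .
\end{equation}
Summing over dyadic $\theta_0$, we obtain
\begin{equation}\label{trace}
\int\la d\ra^{-1/2}|g|^2d\nu_\tau\lesssim e^{-\tau/2}\|g\|^2_{H^1(\nu_\tau)} .
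\end{equation}

\begin{lemma}\label{L:gap}
The form $\int|\nabla_\omega g|^2d\nu_\infty$ on $H^1(\nu_\infty)$ has discrete spectrum. There are $\gamma_0\in(2,3)$ and $c>0$ such that for large $\tau$,
\[
\int|\nabla_\omega g|^2d\nu_\tau\ge(s_0^2+\gamma_0^2+c)\int|g|^2d\nu_\tau\qquad\text{if }\ g\in H^1(\nu_\tau),\ \int g\,d\nu_\tau=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{trace0}, sequences bounded in $H^1(\nu_{\tau_n})$ do not concentrate on $\Sigma$ when $\tau_n\to\infty$ or $\tau_n=\infty$. Off $\Sigma$ they are locally compact in $L^2$, and the densities converge locally uniformly. This gives the discreteness. By lower semicontinuity, it also reduces the inequality to the claim that the limiting form has no eigenvalue $s_0^2+\mu$ with $-s_0^2<\mu\le4$.

Let $g$ be such an eigenfunction. It has a trace at $\theta=0$. The trace does not depend on $\hat x$, since $\theta^{-1}\nabla_{\hat x}g\in L^2(\nu_\infty)$. The function $Z/\Phi$ lies in $H^1(\nu_\infty)$ and solves the same differential equation as $g$. By \eqref{BP}, its $\theta$-derivative at $\theta=0$ is a nonzero constant times $D_\ell(\mu)Y_\ell$. Testing the equation for $g$ with $Z/\Phi$ and integrating by parts gives $D_\ell(\mu)\int g|_{\theta=0}Y_\ell\,d\hat y=0$. By Lemma~\ref{L:D}, the trace vanishes.

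Hardy's inequality now shows that $\Phi g$ and its gradient are in $L^2(S^5)$. Since $\Sigma$ has zero capacity, $\Phi g$ is an eigenfunction of $-\Delta_{S^5}$ with eigenvalue $\mu-4\le0$. So it is a nonzero constant. This contradicts $\int g\,d\nu_\infty=0$.
\end{proof}

Put $|g|_\tau^2=\int(|g|^2+|\partial_\tau g|^2+|\nabla_\omega g|^2)d\nu_\tau$. Let $\cG_\gamma$ be the space of bosonic $g\in H^1_{loc}(\R^6)$ for which
\[
\|g\|_{\cG_\gamma}^2=\|g\|^2_{H^1(\rho<1)}+\int_0^\infty e^{-2\gamma\tau}|g|_\tau^2\,d\tau<\infty .
\]
Note that $\|Jg\|_{L^2(r<\rho<2r)}\lesssim r^{1+\gamma}\|g\|_{\cG_\gamma}$ for $r\ge1$. Let $\cN$ be the bosonic $L^2$ kernel of $H$.

\begin{lemma}\label{L:zero}
The space $\cN$ is finite dimensional and contained in $J\cG_{-\gamma_0}$. There are $\kappa>0$ and a real bosonic solution of $H\Psi=0$, with $(\Psi,\zeta)=0$ for all $\zeta\in\cN$, such that for $\rho\ge1$
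\[
\Psi/J-\psi_0\in\cG_{-1/8},\qquad\psi_0:=\sin\bigl(s_0\log(\kappa\rho/2)-\arg\Gamma(1+is_0)\bigr).
\]
Every bosonic $u\in H^2(\R^6)$ has a decomposition, linear and continuous in $u$,
\begin{equation}\label{decomp}
u=c(u)\Psi+\zeta+u_1,\qquad\zeta\in\cN,\qquad\|u_1/J\|_{\cG_1}\lesssim\|Hu\| .
\end{equation}
\end{lemma}

\begin{proof}
We may work with real functions. The form
\[
\q(g,g_1)=\int\bigl(J^2\nabla g\cdot\nabla g_1+J(HJ)gg_1\bigr)dX
\]
represents $(H(Jg),Jg_1)$. It defines bounded operators $\cL_\gamma:\cG_\gamma\to\cG_{-\gamma}^*$, and $\cL_{-\gamma}$ is the adjoint of $\cL_\gamma$.

Suppose $g$ is supported in $\tau>\tau_1$, with $\tau_1$ large. Write $g=f(\tau)+g^\perp$ with $\int g^\perp d\nu_\tau=0$, and split $g_1$ in the same way. By \eqref{Wb} and \eqref{trace},
\[
\int\partial_\tau g^\perp d\nu_\tau=-\int bg^\perp d\nu_\tau=O(e^{-\tau/4}|g|_\tau).
\]
Therefore $|g|_\tau\asymp|f|+|f'|+|g^\perp|_\tau$, and
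\begin{equation}\label{split}
\begin{split}
\q(g,g_1)={}&\int(f'f_1'-s_0^2ff_1)\,d\tau\\
&+\iint\bigl(\nabla_{\tau,\omega}g^\perp\cdot\nabla_{\tau,\omega}g_1^\perp-s_0^2g^\perp g_1^\perp\bigr)d\nu_\tau d\tau\\
&+O\Bigl(\int e^{-\tau/4}|g|_\tau|g_1|_\tau\,d\tau\Bigr).
\end{split}
\end{equation}
We use two facts about the main terms.
\begin{itemize}
\item[(A)] Let $\varphi(\tau)$ be Lipschitz with $|\varphi'|\le\gamma_0$. For $g_1=e^{2\varphi}g^\perp$, the second term is at least $c\int e^{2\varphi}|g^\perp|_\tau^2d\tau$. This follows from Lemma~\ref{L:gap} and the identity $v'(e^{2\varphi}v)'=((e^\varphi v)')^2-\varphi'^2e^{2\varphi}v^2$.
\item[(B)] For $\gamma\ne0$, the map $\partial_\tau^2+s_0^2:e^{\gamma\tau}H^1(\R)\to e^{\gamma\tau}H^{-1}(\R)$ is an isomorphism. This is seen by the Fourier transform.
\end{itemize}

Let $0<|\gamma|\le\gamma_0$. Absorbing the error in \eqref{split}, we get $\|g\|_{\cG_\gamma}\lesssim\|\cL_\gamma g\|$ for $g$ supported in $\tau>\tau_1$. A cutoff and the interior energy estimate then give $\|g\|_{\cG_\gamma}\lesssim\|\cL_\gamma g\|+\|g\|_{L^2(\rho<C)}$ for all $g\in\cG_\gamma$. So $\cL_\gamma$ has finite dimensional kernel and closed range.

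Next let $g\in\ker\cL_\gamma$, and let $\gamma'\ne0$ satisfy $\max(-\gamma_0,\gamma-\frac14)\le\gamma'<\gamma$. Cut $g$ off to $\tau>\tau_1$, apply (A) with $\varphi=\min(-\gamma'\tau,n-\gamma\tau)$, and let $n\to\infty$. This gives $g^\perp\in\cG_{\gamma'}$. By \eqref{split} we also have $f''+s_0^2f\in e^{\gamma'\tau}H^{-1}$. By (B), $f$ differs from an element of $e^{\gamma'\tau}H^1$ by a combination of $\cos s_0\tau$ and $\sin s_0\tau$. Iterating, we find that each $g\in\ker\cL_1$ satisfies
\[
g-a_1\cos s_0\tau-a_2\sin s_0\tau\in\cG_{-1/8}\qquad(\rho\ge1)
\]
for some $(a_1,a_2)$, and that $g\in\cG_{-\gamma_0}$ if $a_1=a_2=0$. The latter case occurs exactly when $Jg\in\cN$.

We claim that the pairs $(a_1,a_2)$ fill exactly one line. For $g,\tilde g\in\ker\cL_1$ and a cutoff $\eta(\tau)$ falling from $1$ to $0$,
\[
0=\q(g,\eta\tilde g)-\q(\eta g,\tilde g)=\iint\eta'(\tilde g\,\partial_\tau g-g\,\partial_\tau\tilde g)\,d\nu_\tau d\tau .
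\]
Translating $\eta$ to infinity gives $a_1\tilde a_2=a_2\tilde a_1$. Suppose now that all pairs vanish, and put $g_*=(1-\eta)\cos s_0\tau$. By \eqref{split}, $\q(g_*,\cdot)$ extends to a bounded functional on $\cG_{1/8}$. This functional annihilates $\ker\cL_{1/8}$, since that kernel lies in $\cG_{-1}$ and $g_*\in\cG_1$. So it equals $\cL_{-1/8}g_1$ for some $g_1$. Then $g_*-g_1\in\ker\cL_1$ has the pair $(1,0)$, a contradiction.

This produces $\Psi$ and $\kappa$. Since $\gamma_0>2$, the integrals $(\Psi,\zeta)$ converge absolutely, and we make them vanish by adding an element of $\cN$ to $\Psi$. Finally, if $u\in H^2$, then $u/J\in\cG_1$ and $\|\cL_1(u/J)\|\lesssim\|Hu\|$. Projecting $u/J$ onto $\ker\cL_1$ gives \eqref{decomp}, because $\cL_1$ has closed range.
\end{proof}

\begin{lemma}\label{L:inner}
Let $u\in H^2$ be bosonic and orthogonal to $\cN$. Let $L$ be large and $n=L^{-1}\|u\|+L\|Hu\|$. Then $|c(u)|\lesssim n$ and
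\[
\|u-c(u)\Psi\|_{L^2(\rho<r)}\lesssim n\bigl(r^2L^{-1}+L^{2-\gamma_0}\bigr),\qquad r\ge1 .
\]
In particular, $\|u\|_{L^2(\rho<r)}\lesssim nr$ for $1\le r\lesssim L$.
\end{lemma}

\begin{proof}
In \eqref{decomp} we have $\|u_1\|_{L^2(\rho<r)}\lesssim nr^2/L$ and $\|\zeta\|_{L^2(\rho>r)}\lesssim r^{1-\gamma_0}\|\zeta\|$. The norm of $\Psi$ on $L<\rho<2L$ is comparable to $L$. Restricting \eqref{decomp} to this annulus gives $|c|\lesssim n+L^{-\gamma_0}\|\zeta\|$. Both $u$ and $\Psi$ are orthogonal to $\zeta$, so
\[
\int_{\rho<L}|\zeta|^2=-\int_{\rho>L}u\bar\zeta+c\int_{\rho>L}\Psi\bar\zeta-\int_{\rho<L}u_1\bar\zeta .
\]
Summing over dyadic annuli and using $2<\gamma_0<3$, we bound the right-hand side by $CL^{2-\gamma_0}(n+|c|)\|\zeta\|$. Hence $|c|\lesssim n$ and $\|\zeta\|\lesssim nL^{2-\gamma_0}$.
\end{proof}

\subsection{Dispersive estimate at low energies}

The operator $L^2H$ is unitarily equivalent, by a dilation, to
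\[
H^L=-\Delta+\sum_\alpha L^2V(Lx_\alpha).
\]
Define $h^L$ and $H^L_\alpha$ in the same way. Then \eqref{ES} becomes
\begin{equation}\label{ESL}
|e^{-ith^L}(x,x')|\lesssim|t|^{-1/2}(L^{-1}+|x|)^{-1}(L^{-1}+|x'|)^{-1}+|t|^{-3/2}.
\end{equation}

Call a differential operator \emph{tame} if its coefficients are bounded with all derivatives, vanish for $\rho\le10$, and if on each tube $|x_\alpha|\le2$ the operator involves only $y_\alpha$ and $\nabla_{y_\alpha}$. For tame $Q$ and $L\ge1$, the commutator $[H^L,Q]=[-\Delta,Q]$ is tame, has order at most one higher, and does not depend on $L$.

To produce tame operators, fix a radial $\eta_0\in C_c^\infty(\{|x|<3\})$ with $0\le\eta_0\le1$ and $\eta_0=1$ for $|x|\le2$. Put $\Pi(X)=X-\sum_\alpha\eta_0(x_\alpha)X_\alpha$, where $X_\alpha$ is the point with coordinates $(x_\alpha,0)$ in the frame $\alpha$. Then $|\Pi(X)-X|\le9$. If $f$ is constant for $\rho\le30$, then $f\circ\Pi$ is constant for $\rho\le21$ and depends only on $y_\alpha$ on the tube $|x_\alpha|\le2$.

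\begin{lemma}\label{L:ell}
\textup{(a)} If $Q$ is tame of order $k$, then uniformly in $L\ge1$ and $Y$,
\[
\|Qu\|_{L^2(B(Y,1))}\lesssim\sum_{j\le\lceil k/2\rceil}\|(H^L)^ju\|_{L^2(B(Y,C))}.
\]
\textup{(b)} For $1\le r\le\la Y\ra$,
\[
|u(Y)|\lesssim r^{-2}\bigl(r^{-1}+\la d(Y)\ra^{-1}\bigr)\sum_{j\le2}r^{2j}\|H^ju\|_{L^2(B(Y,Cr))}.
\]
\textup{(c)} For $\varphi\in C_c^\infty(\R)$ and sets $S,S'$ we have $\|\one_S\varphi(H^L)\one_{S'}\|\lesssim\la\operatorname{dist}(S,S')\ra^{-N}$, uniformly in $L>0$.
\end{lemma}

\begin{proof}
(a) Off the tubes $|x_\alpha|\le1$ this is interior regularity for $\Delta$. In a tube use a cutoff $\eta=\eta_0(x)\eta_1(y)$. Since $h^L\ge0$ commutes with $\Delta_y$,
\begin{align*}
\|\nabla_y(\eta u)\|^2&\le\operatorname{Re}(H^Lu,\eta^2\bar u)+\||\nabla\eta|u\|^2,\\
\|\Delta_y(\eta u)\|&\le\|\eta H^Lu\|+\|[\Delta,\eta]u\| .
\end{align*}
The last term contains $\nabla_xu$ only where $|x|\ge2$. This proves (a) for $k\le2$. For larger $k$, write $Q$ as a sum of products $Q_2Q'$ of tame operators of orders $2$ and $k-2$. Then use $H^LQ'=Q'H^L+[H^L,Q']$ and induction.

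(b) For bounded $r$ this is interior regularity. For large $r$ we dilate to $H^L$ with $L=r/40$. Extend $(1+\lambda)^{-2}$ from $[0,\infty)$ to a smooth function that vanishes for $\lambda\le-1$ and has mean zero. Its Fourier transform is $O(\min(|t|^{3/4},t^{-2}))$. So \eqref{ESL} gives $(1+h^L)^{-2}(x,x)\lesssim1+(L^{-1}+|x|)^{-2}$. Combining this with the Sobolev inequality in $y$, we get
\[
|w(x,y)|\lesssim\bigl(1+(L^{-1}+|x|)^{-1}\bigr)\|(1+H_\alpha^L)^2w\| .
\]
Apply this to $w=\eta u$, estimate the commutators by (a), and scale back. Points away from the tubes are covered by interior regularity.

(c) Let $L\ge1$. Let $f$ be a bounded, smoothed distance to $S'$, with uniformly bounded derivatives of positive order and constant for $\rho\le30$. Conjugation by $e^{\theta f\circ\Pi}$, $0<\theta\le1$, changes $H^L$ by $\theta$ times a tame operator of first order. For bounded $z$ take $\theta=c|\im z|$. By (a) and a Neumann series,
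\[
\|\one_S(H^L-z)^{-1}\one_{S'}\|\lesssim|\im z|^{-1}e^{-c|\im z|\operatorname{dist}(S,S')}.
\]
The Helffer--Sj\"ostrand formula gives (c). For $L\le1$ the potential is uniformly bounded, and the same argument works without $\Pi$.
\end{proof}

Part (b) shows that $|\Psi(Y)|\lesssim\la Y\ra^{-1}$.

\begin{cor}\label{C:bern}
Let $L$ be large, and let $u$ be bosonic with spectral support in $0<H\le8L^{-2}$. Then for all $Y$,
\begin{align*}
|u(Y)|&\lesssim L^{-1}\bigl(\la Y\ra^{-1}+L^{-1}\bigr)\|u\|,\\
|u(Y)-c(u)\Psi(Y)|&\lesssim L^{-1-\delta}\|u\| .
\end{align*}
\end{cor}

\begin{proof}
Let $\|u\|=1$, so that $|c(u)|\lesssim L^{-1}$. If $\la Y\ra\ge L$, use Lemma~\ref{L:ell}(b) with $r=L$. Otherwise apply it to $u-c(u)\Psi$ with $r=\la Y\ra$, and use Lemma~\ref{L:inner} for $u$, $Hu$ and $H^2u$. This gives $|u(Y)-c(u)\Psi(Y)|\lesssim L^{-1}(L^{-1}+L^{2-\gamma_0}r^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:low}]
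We compare $H$ with the Bessel equation $-k''-s_0^2k=ze^{2\tau}k$. Let $\psi_1=s_0^{-2}\psi_0'$, so that $\psi_0'\psi_1-\psi_0\psi_1'=1$. For $z\notin\R$, let $k_z$ be the multiple of $K_{is_0}(\sqrt{-z}\,\rho)$ given by
\[
k_z=\psi_1+M(z)\psi_0+O(|z|\rho^2),\qquad M(z)=s_0^{-1}\cot\bigl(s_0\log(\sqrt{-z}/\kappa)\bigr).
\]
This is the small argument expansion of $K_{is_0}$, and it can be differentiated in $\tau$. Thus $M$ is the Weyl function for the boundary condition $k\sim c\psi_0$ at $\rho=0$. A computation gives $\pi^{-1}\im M(\lambda+i0)=m(\lambda)$ for $\lambda>0$.

Let $z=z'/L^2$ with $\frac18\le\operatorname{Re}z'\le8$ and $0<|\im z'|\le1$. Then $M(z)$ is bounded, $|k_z|+|k_z'|\lesssim(1+\rho/L)^{1/2}$, and $k_z$ decays exponentially. Put $r=L^{9/10}$. Let $\eta(\tau)$ equal $1$ for $\rho\le r$ and $0$ for $\rho\ge2r$, and set $e_z=(1-\eta)Jk_z$. By \eqref{radial}, \eqref{Wb} and \eqref{trace},
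\[
(H-z)e_z=J\rho^{-2}(\eta''k_z+2\eta'k_z')+O_{L^2}(r^{-5/4}).
\]
The first term has norm $O(1/r)$. Its pairing with $\Psi$ is
\[
\int\eta'(\psi_0k_z'-\psi_0'k_z)\,d\tau+O(r^{-1/8})=1+O(L^{-\delta}).
\]
Let $f\perp\cN$ be bosonic with $\|f\|=1$, and let $u=(H-z)^{-1}f$. Then $\|u\|\le L^2/|\im z'|$, and Lemma~\ref{L:inner} applies with $n\lesssim L/|\im z'|$. Therefore
\[
(f,e_z)=(u,(H-z)e_z)=c(u)+O\bigl(L^{1-\delta}|\im z'|^{-1}\bigr).
\]

Now let $\varphi\in C_c^\infty((\frac18,8))$. For the rest of the proof, each error term carries a factor $\|\varphi\|_{C^M}$ with a fixed $M$. The Helffer--Sj\"ostrand formula gives
\[
c\bigl(\varphi(L^2H)f\bigr)=(f,e_\varphi)+O(L^{-1-\delta}),\qquad e_\varphi=(1-\eta)Jk_\varphi .
\]
Here $k_\varphi=\int\varphi(L^2\lambda)\psi^\lambda m(\lambda)\,d\lambda$, where $\psi^\lambda$ is the solution at energy $\lambda$ asymptotic to $\psi_0$ at $\rho=0$. To see this, write $k_z$ as an entire function of $z$ plus $M(z)\psi^z$. We have $|k_\varphi|\lesssim L^{-2}$. Parseval's identity for the Weyl--Titchmarsh transform \cite[Ch.~9]{CL} reads
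\[
\int k_\varphi k_{\varphi_1}\,\rho\,d\rho=\int(\varphi\varphi_1)(L^2\lambda)\,m(\lambda)\,d\lambda .
\]
It follows that $\|e_\varphi\|\lesssim L^{-1}$, and that $(e_\varphi,e_{\varphi_1})$ equals the last integral up to $O(L^{-2-\delta})$.

Since $e_\varphi$ is supported in $\rho\ge r$, its projection onto $\cN$ is $O(r^{1-\gamma_0}L^{-1})$. By Corollary~\ref{C:bern} and duality, we conclude that
\[
\varphi(L^2H)P\delta_Y=\Psi(Y)e_\varphi+O_{L^2}(L^{-1-\delta})
\]
uniformly in $Y$. Take $\varphi(\lambda)=e^{-it\lambda/L^2}\chi(\lambda)$, and fix $\varphi_1$ equal to $1$ on the support of $\chi$. The kernel of $U_L(t)$ is $(\varphi(L^2H)P\delta_X,\varphi_1(L^2H)P\delta_Y)$, and the proposition follows.
\end{proof}

\subsection{Minimal velocity bounds}

The next estimate is standard for fixed $L$. We need it to be uniform down to the threshold.

\begin{lemma}\label{L:mv}
Let $\varphi\in C_c^\infty((0,\infty))$ and $0<\vt<1$. Uniformly in $L\in2^\Z$ and $T\ge1$,
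\[
\bigl\|\one_{\rho\le T^{1-\vt}}\,e^{\pm iTH^L}\varphi(H^L)P\,\one_{\rho\le T^{1-\vt}}\bigr\|\lesssim T^{-N}.
\]
\end{lemma}

\begin{proof}
By complex conjugation, one sign suffices. We may assume that $\varphi$ is supported in a small open interval $I$ around a given $\lambda>0$.

We use Theorem~1.1 of Hunziker, Sigal and Soffer \cite{HSS}. Let $\mathbf H$ and $A$ be self-adjoint. Suppose that all iterated commutators of $A$ with $f(\mathbf H)$, $f\in C_c^\infty$, are bounded, and that $i[\mathbf H,A]\ge\theta>0$ on the spectral subspace of $I$. Then
\[
\|\one_{A\le\theta T/4}\,e^{-iT\mathbf H}\varphi(\mathbf H)\,\one_{A\ge-\theta T/4}\|\lesssim T^{-N}.
\]
To get uniform constants, we apply this to the direct sum over $L$ of the operators $H^L$ on bosonic functions.

For $L\le L_0$, let $A$ be the generator of dilations. The Mourre estimate holds on a small interval for each fixed $L$, by \cite{PSS,FH}. It is uniform for small $L$, since $i[H^L,A]=2H^L+O(L^2)$.

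For $L>L_0$, let $A=\frac1{2i}(a\cdot\nabla+\nabla\cdot a)$ with $a=(f\circ\Pi)\,\Pi$. Here $f$ is smooth and radial, vanishes for $\rho\le30$, and equals $1$ for $\rho\ge40$. Then $A$ commutes with $P$ and with the potential. Its iterated commutators with $H^L$ are tame operators of second order which do not depend on $L$. By Lemma~\ref{L:ell}(a) and the Helffer--Sj\"ostrand formula, the commutators with functions of $H^L$ are uniformly bounded.

In both cases, local elliptic estimates and Lemma~\ref{L:ell}(c) show that $A^k\varphi_1(H^L)\la X\ra^{-k}$ is uniformly bounded for $\varphi_1\in C_c^\infty$ and every $k$. Hence
\[
\|\one_{|A|\ge\theta T/4}\,\varphi_1(H^L)\one_{\rho\le T^{1-\vt}}\|\lesssim T^{-\vt k}.
\]
Taking $\varphi_1=1$ on the support of $\varphi$, we see that the lemma follows once the Mourre estimate is proved for $L>L_0$, with $L_0$ large and $I$ small.

The function $(i[H^L,A]-2H^L)u$ is supported in $d\le50$, and its norm is $O(\|u\|+\|H^Lu\|)$. So it suffices to prove the following claim. Let $L_n\to\infty$, and let $u_n$ be bosonic unit vectors whose spectral supports for $H^{L_n}$ shrink to $\{\lambda\}$. Then $\|\one_{d\le50}u_n\|\to0$.

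We first show that $u_n\to0$ in $L^2_{loc}$. By Lemma~\ref{L:inner}, $\limsup\|u_n\|_{L^2(\rho<r)}\lesssim r$. By Lemma~\ref{L:ell}(b), $|u_n|\lesssim_r1+1/d$ for $\rho\ge r$. Off $\Sigma$ we have interior regularity for $\Delta$. Thus every subsequence has a further subsequence converging in $L^2_{loc}$ to some $u\in L^2$.

Write $u_n=J_ng_n$ with $J_n=L_n^2J(L_n\cdot)$, and write $u=J_0g$. On each annulus we have $J_n\lesssim J_0$ and $J_n\to J_0$ pointwise, and the rescaled potentials $L_n^2W(L_n\cdot)$ tend to zero boundedly, by \eqref{Wb}. Caccioppoli's inequality for the form $\q$ shows that $J_n\nabla g_n$ is bounded in $L^2$ on the annulus. Its weak limit is $J_0\nabla g$.

Let $e$ be an eigenfunction of the form in Lemma~\ref{L:gap}, with eigenvalue $\mu_e$. Test the equation for $u_n$ with $J_nf_1(\tau)e(\omega)$, where $f_1\in C_c^\infty(\R)$, and let $n\to\infty$. We find that $f_e=\int ge\,d\nu_\infty$ solves
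\[
-f_e''+(\mu_e-s_0^2)f_e=\lambda e^{2\tau}f_e .
\]
No nonzero solution of this Bessel equation lies in $L^2(\rho\,d\rho)$ at infinity. So every $f_e$ vanishes, and $u=0$.

It remains to treat the distant parts of the tubes. Let $B=\one_{|x_\alpha|\le50}$. By \eqref{ESL}, $\|Be^{-isH^L_\alpha}B\|\lesssim\la s\ra^{-1/2}$. The $TT^*$ argument gives
\begin{equation}\label{kato}
\int_0^S\|Be^{-isH^L_\alpha}w\|^2ds\lesssim S^{1/2}\|w\|^2,\qquad S\ge1,\quad L\ge1 .
\end{equation}
Consequently $\|Bw\|\lesssim S^{-1/4}\|w\|+S\|(H^L_\alpha-\lambda)w\|$. For large $r$, choose a cutoff $j$ supported in $\{\theta_\alpha<\pi/6,\ \rho>r\}$, equal to $1$ on $\{|x_\alpha|\le50,\ \rho\ge2r\}$, depending only on $y_\alpha$ in the tube, and with derivatives $O(1/r)$. Then $r[H^L,j]$ is tame. Taking $w=ju_n$, we obtain $\limsup\|Bu_n\|\lesssim S^{-1/4}+S/r$. Let $r\to\infty$ and then $S\to\infty$.
\end{proof}

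\subsection{Multiple scattering expansions}

For $\im z>0$, let $R$, $R_0$, $R_\alpha$ be the resolvents of $H$, $-\Delta$, $H_\alpha$ at $z$. Put $\cT_\alpha=V_\alpha-V_\alpha R_\alpha V_\alpha$, so that $\cT_\alpha R_0=V_\alpha R_\alpha$, and put $\one_\alpha=\one_{|x_\alpha|\le1}$. Define the Faddeev operator on $L^2(\R^6)^3$ by
\[
(\cK a)_\alpha=V_\alpha R_\alpha\sum_{\beta\ne\alpha}\one_\beta a_\beta .
\]
Define triples of operators by $a_1=(V_\alpha R_\alpha)_\alpha$ and $a_{k+1}=\cK a_k$. Let $M_0=R_0$ and $M_k=(-1)^kR_0\sum_\alpha a_{k,\alpha}$. Let $S_0=\sum_\alpha V_\alpha R_0$ and $S_k=\sum_{\alpha\ne\beta}V_\alpha R_0a_{k,\beta}$. Since $(1+V_\alpha R_0)V_\alpha R_\alpha=V_\alpha R_0$, we have $(H-z)M_k=(-1)^k(S_{k-1}+S_k)$ for $k\ge1$. Summing in $k$ gives
\begin{equation}\label{fad}
R=\sum_{k=0}^KM_k-(-1)^KRS_K .
\end{equation}
The resolvent identity also shows that $a=(V_\alpha Rf)_\alpha$ solves
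\begin{equation}\label{fadeq}
a=a_1f-\cK a .
\end{equation}

If $M(z)=i\int_0^\infty e^{izs}\check M(s)\,ds$, we call $\check M$ the time profile of $M$. For example, $\check R(s)=e^{-isH}$. The profiles $\check M_k(s)$ are bounded on $H^{-4}$, with polynomial growth in $s$. For $0<\im z\le1$ and $s=-4,-2,0,2$, each of the resolvents maps $H^s$ to $H^{s+2}$ with norm $O(\la z\ra/\im z)$. Recall that $H^4(\R^6)\subset L^\infty$.

\begin{lemma}\label{L:gauss}
For $t\ge1$ we have $\|\check M_k(t)\|_{1\to\infty}+\|\check a_k(t)\|_{1\to\infty}\lesssim_kt^{-2}\log^k(2+t)$.
\end{lemma}

\begin{proof}
Each $M_k$ is a sum of chains $R_0\cT_{\alpha_k}R_0\cdots\cT_{\alpha_1}R_0$ with $\alpha_{j+1}\ne\alpha_j$. Since $\cT_\alpha=V_\alpha-V_\alpha R_0\cT_\alpha$, each $a_{k,\alpha}$ is $V_\alpha$ times a sum of such chains. So it suffices to bound one chain with $k\ge1$. Its profile is an integral of products of free flights $e^{it_j\Delta}$, $0\le j\le k$, and collisions of durations $\sigma_j$, $1\le j\le k$, with total time $t$. The collision of the pair $\alpha$ is given by the operator-valued measure
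\[
V\,\delta_0(d\sigma)-i\,(Ve^{-i\sigma h}V)\otimes e^{i\sigma\Delta_y}\,d\sigma .
\]

Let $C$ be a positive definite $2\times2$ matrix, acting on $\R^3\times\R^3$. A \emph{chirp of covariance $C$} is a function $(\det C)^{-3/2}\exp(\frac i4C^{-1}X\cdot X+i\ell(X))$, with $\ell$ real and affine. Let $P_x$ and $P_y$ be the coordinate projections in the frame $\alpha$. Up to constant factors, Gaussian integration gives the following rules.
\begin{itemize}
\item[(i)] Translations and modulations preserve $C$. The operators $e^{is\Delta}$ and $e^{is\Delta_y}$, $s\ge0$, replace $C$ by $C+sI$ and $C+sP_y$.
\item[(ii)] Multiplication by $e^{i|x-a|^2/4}$ replaces $C$ by $(C^{-1}+P_x)^{-1}$ and produces the factor $(1+C_{xx})^{-3/2}$.
\item[(iii)] Integration in $x$, followed by multiplication by $e^{i|x-a|^2/4}$, replaces $C$ by $P_x+C_{yy}P_y$. The integral is a Fresnel integral. It is justified by a Gaussian damping factor, under which it stays uniformly bounded.
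\end{itemize}

Every collision is a superposition of these operations. First, $V(x)=\int e^{i|x-a|^2/4}\tilde V(a)\,da$ with $\tilde V$ a Schwartz function. For $\sigma\le1$, the Dyson series and $\hat V\in L^1$ express $Ve^{-i\sigma h}$ as $e^{i\sigma\Delta_x}$ followed by a superposition of translations and modulations of bounded total mass. For $\sigma\ge1$, \eqref{smooth} shows that the kernel of $Ve^{-i\sigma h}V$ is a superposition of the functions $e^{i|x-a|^2/4}e^{i|x'-a'|^2/4}$, of total mass $O(\sigma^{-1/2})$. So each collision begins with (ii), and the total mass is bounded by a multiple of $d\mu(\sigma)=\delta_0(d\sigma)+\la\sigma\ra^{-1/2}d\sigma$.

Apply the chain to $\delta_Y$. The first flight produces a chirp of covariance $t_0I$. Before the $j$-th collision we have $C\ge t_{j-1}I$. Operation (ii) then leaves $C\ge t_{j-1}P_y$. After the collision and the next flight,
\[
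C\ge t_jI+(t_{j-1}+\sigma_j)P_y\qquad\text{in the frame }\alpha_j .
\]
By \eqref{rot}, the next collision has $C_{xx}\ge\frac34(t_{j-1}+\sigma_j+t_j)$. One of the $2k+1$ times is at least $t/(2k+1)$. After that step $C\gtrsim_kI$, and this persists under the remaining operations. So at the end $\det C\gtrsim_k\la t_k\ra\la t_{k-1}+\sigma_k+t_k\ra$. The kernel of the chain is therefore bounded by a multiple of the integral of
\[
\la t_0\ra^{-3/2}\la t_k\ra^{-3/2}\prod_{j=1}^k\la t_{j-1}+\sigma_j+t_j\ra^{-3/2}
\]
against $\delta(t-\sum t_j-\sum\sigma_j)\prod dt_j\prod d\mu(\sigma_j)$.

Use the delta function to eliminate a variable of size at least $t/(2k+1)$. Integrate out the remaining $\sigma_j$ by means of $\int\la s+\sigma\ra^{-3/2}d\mu(\sigma)\lesssim\la s\ra^{-1}$. If the large variable is $\sigma_j$, its factor and the density of $\mu$ give $t^{-2}$. If it is $t_j$, the two factors containing it give at most $t^{-2}$. Bound each other factor $\la t_{i-1}+t_i\ra^{-1}$ by $\la t_i\ra^{-1}$ if it precedes the large variable, and by $\la t_{i-1}\ra^{-1}$ if it follows it. Each remaining interior $t_i$ then contributes one logarithm, and $t_0$, $t_k$ contribute constants.
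\end{proof}

\begin{lemma}\label{L:K}
Let $t\ge2$, $\im z=1/t$, $\lambda=|z|^{1/2}$, $\alpha\ne\beta$ and $r\ge100$. Then
\begin{gather}
\|\one_\alpha R_0\one_\beta\|\lesssim\la\lambda\ra^{-1/4},\qquad\|\cK\|^2\lesssim\la\lambda\ra^{-1/2}\log t,\label{K1}\\
\|\cK\one_{\rho\ge r}\|^2\lesssim r^{-1/2}\bigl(\lambda^{-1/2}\log t+\la\lambda\ra^{3/2}\bigr).\label{K2}
\end{gather}
\end{lemma}

\begin{proof}
Use the frame $\alpha$. For fixed $y$, the support of $\one_\beta$ is a ball of radius $2$ in $x$ centred at $\pm\sqrt3y$. The free dispersive estimate in $x$ therefore gives $\|\one_\alpha e^{is\Delta}\one_\beta\|\lesssim\la s\ra^{-3/2}$, as in \cite{IO}. This bound persists if we insert a convolution with a measure of bounded mass. It proves the first estimate for $\lambda\le1$.

For $\lambda\ge1$, use smooth cutoffs in the momenta $\xi_\alpha,\xi_\beta$ dual to $x_\alpha,x_\beta$ to split $R_0$ into three parts. Where both momenta are at most $c\lambda$, the multiplier is $O(\lambda^{-2})$. Where one of them is at least $c\lambda/2$, the local smoothing estimate for the corresponding pair bounds the contribution of times $s\le S$ by $S^{1/2}\lambda^{-1/2}$. The times $s\ge S$ contribute $S^{-1/2}$. Take $S=\lambda^{1/2}$.

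Now let $f=\one_\beta f$. The Fourier transform in $y$ of $\cT_\alpha R_0f$ is $\cT(k)\hat g_k(\cdot,p)$. Here $k^2=z-|p|^2$ with $\im k>0$, $\cT(k)=V-V(h-k^2)^{-1}V$, and
\[
g_k(x,y)=\one_{|x|\le1}\int\frac{e^{ik|x-x'|}}{4\pi|x-x'|}f(x',y)\,dx' .
\]
We have $\|g_k(\cdot,y)\|\lesssim\la y\ra^{-1}\|f(\cdot,y)\|$. Also $\|\cT(k)\|\lesssim1+|k|^{-1}$ by \eqref{JK}. The number $k$ is constant on each sphere $|p|=\varrho$. There we use the trace inequality
\[
\int_{|p|=\varrho}\|\hat g(\cdot,p)\|^2\,dS(p)\lesssim\varrho^{2s-1}\||y|^sg\|^2,\qquad\tfrac12<s<\tfrac32,
\]
with $s=1$ and $s=\frac34$. If $f$ is supported in $\rho\ge r'$ for some $r'\ge0$, we obtain
\begin{equation}\label{sphere}
\int_{|p|=\varrho}\|\hat g_k(\cdot,p)\|^2\,dS(p)\lesssim\min\bigl(\varrho,\ \varrho^{1/2}\la r'\ra^{-1/2}\bigr)\|f\|^2 .
\end{equation}
In the region $|k|\le1$, multiply \eqref{sphere} by $|z-\varrho^2|^{-1}$ and integrate in $\varrho$. This region contributes at most $C\min(1,(\lambda\la r'\ra)^{-1/2})\log t\,\|f\|^2$ to $\|\cT_\alpha R_0f\|^2$.

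In the region $|k|\ge1$, the operator $\cT(k)$ is bounded. So the bound for $\one_\alpha R_0\one_\beta$ completes the proof of \eqref{K1}. For \eqref{K2}, integrate \eqref{sphere} with $r'=r$ over $\varrho\le2\lambda+2$. For larger $\varrho$ we have $\im k\ge\varrho/2$, while $|x-x'|\ge r/4$. So \eqref{sphere} holds with an additional factor $e^{-\varrho r/4}$, which is integrable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:high}]
The operator $e^{-itH}(1-\psi(H/\Lambda))$ is the integral of $e^{-i(t-s)H}$ against a measure in $s$ of bounded mass, supported in $|s|\le1$. Insert \eqref{fad}. By Lemma~\ref{L:gauss}, the terms $M_k$ contribute $O(t^{-2}\log^Kt)$. The remainder is a constant times
\[
\int_{\im z=1/t}e^{-itz}\bigl(1-\psi(z/\Lambda)\bigr)RS_K\,dz .
\]
The first two and the last two resolvents in $RS_K$ gain four derivatives at each end. Hence, by \eqref{K1},
\[
\|RS_K\|_{1\to\infty}\lesssim(t\la z\ra)^4\|\cK\|^{K-2}\lesssim(t\la z\ra)^4\bigl(\la z\ra^{-1/4}\log t\bigr)^{(K-2)/2}.
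\]
For large $K$, the part $|z|\ge\Lambda^{1/2}$ of the integral is $O(t^{-2})$. On the rest we have $|1-\psi(z/\Lambda)|\lesssim\Lambda^{-M/2}$, so this part is $O(t^{-2})$ for large $M$.
\end{proof}

\subsection{The remaining energies}

\begin{proof}[Proof of Proposition~\ref{P:mid}]
Let $\vt$ be small compared with $\eps$, and put $\eps'=\vt/3$. We call a quantity \emph{negligible} if it is $O(t^{-N})$ for every $N$. We write $A\lessapprox B$ if $A\lesssim t^{C\vt}B$ with an absolute constant $C$. This notation absorbs logarithms, and also fixed powers of $L$ when $L$ is bounded. For bounded $L$ we use the Sobolev inequality in place of Corollary~\ref{C:bern}. Note that $t^\eps/2\le t/L^2\le t^2$.

We estimate the kernel $U_L(t)(X,Y)$. If $|X|,|Y|\le t^{1-\vt}/L$, it is negligible. This follows from Lemma~\ref{L:mv} with $T=t/L^2$, together with interior regularity on unit balls around $X$ and $Y$. The kernel is symmetric, so we may assume that
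\[
|Y|\ge t^{1-\vt}/L .
\]
Put $r=Lt^\vt$ and $f_X=\chi(L^2H)P\delta_X$. By Lemma~\ref{L:ell}(c), $f_X$ is negligible in $L^1$ outside six balls of radius $r$. So Corollary~\ref{C:bern} gives
\begin{equation}\label{fX}
\|f_X\|\lessapprox L^{-1},\qquad\|f_X\|_{L^1}\lessapprox L^2 .
\end{equation}

Let $\chi_1\in C_c^\infty((\frac18,8))$ equal $1$ on $[\frac15,5]$, and write $z=E+i/t$. Up to a negligible error,
\begin{equation}\label{rep}
U_L(t)(X,Y)=\frac1{2\pi i}\int e^{-itz}\chi_1(L^2E)\,(f_X,R(z)\delta_Y)\,dE .
\end{equation}
Indeed, this is the Laplace inversion formula if $\chi_1$ is omitted. On the support of $1-\chi_1(L^2E)$, each integration by parts in $E$ gains a factor $L^2/t$.

Insert \eqref{fad}. The term $M_k$ is the integral of $(f_X,\check M_k(s)\delta_Y)$ against a function of $s$ bounded by $CL^{-2}\la(t-s)/L^2\ra^{-N}$. The times $s\le t/2$ are negligible, by the polynomial bounds in $H^{-4}$. By Lemma~\ref{L:gauss} and \eqref{fX}, the other times contribute
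\begin{equation}\label{explicit}
\lessapprox L^2t^{-2}\lesssim t^{-1-\eps}.
\end{equation}

Let $\|\cdot\|_*$ denote the norm in $L^2(dE;L^2)$ over $\frac18\le L^2E\le8$, and put $a=(V_\alpha Rf_X)_\alpha$. By \eqref{K1}, the remainder in \eqref{rep} is at most
\begin{equation}\label{rem}
C\,\|a\|_*\,\|a_K\delta_Y\|_* .
\end{equation}
For these $E$ and large $t$, Lemma~\ref{L:K} gives
\begin{equation}\label{small}
\|\cK\|\lessapprox1,\qquad\|\cK\one_{\rho\ge r}\|\le t^{-\vt/20}.
\end{equation}
This reduces both factors in \eqref{rem} to the region $\rho<r$, as we now show.

\emph{The first factor.} By \eqref{fadeq}, $(1+\cK\one_{\rho\ge r})a=a_1f_X-\cK\one_{\rho<r}a$. Hence
\[
\|a\|_*\lessapprox\|a_1f_X\|_*+\|\one_{\rho<r}a\|_* .
\]
By Plancherel's theorem and \eqref{kato} for the unscaled operator, $\|a_1f_X\|_*\lesssim t^{1/4}\|f_X\|$. Let $B=\one_{\rho<r}\one_{d\le1}$. The first bound in Corollary~\ref{C:bern} gives $\|B\chi_1(L^2H)P\|\lessapprox L^{-1/2}$. We use this for $|s|\le L^2t^{2\vt}$, and Lemma~\ref{L:mv} for larger $|s|$, to get
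\[
\int\|Be^{-isH}\chi_1^2(L^2H)PB\|\,ds\lessapprox L .
\]
By $TT^*$ and Plancherel's theorem, $\|\one_{\rho<r}a\|_*\lessapprox L^{1/2}\|f_X\|$. Since $L^2\le2t$, we conclude that
\begin{equation}\label{first}
\|a\|_*\lessapprox t^{1/4}L^{-1}.
\end{equation}

\emph{The second factor.} Iterate $a_{k+1}=\cK\one_{\rho<r}a_k+\cK\one_{\rho\ge r}a_k$, and use \eqref{small} and $\|a_3\delta_Y\|\lesssim t^4$. If $K$ is large in terms of $\vt$, then
\[
\|a_K\delta_Y\|_*\lessapprox t^{-10}+\sum_{k=3}^{K-1}\|\one_{\rho<r}a_k\delta_Y\|_* .
\]
Fix $k\ge3$, and put $w(z)=\one_{\rho<r}a_k(z)\delta_Y$ and $t'=t^{1-2\vt}$. Split the profile of $w$ with a smooth cutoff $\eta(s/t')$, where $\eta\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. The profile is supported in a set of measure $O(r^3)$ in $\R^6$. By Lemma~\ref{L:gauss} and Plancherel's theorem, the part with $s\ge t'$ contributes at most $Cr^{3/2}t'^{-3/2}\log^kt$ to $\|w\|_*$.

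The part with the cutoff $\eta(s/t')$ is the convolution in $E$ of $w(E+i/t')$ with a function bounded by $Ct'\la t'E\ra^{-N}$. Since $t'/L^2\gtrsim t^{\eps-2\vt}$ and $w$ is polynomially bounded, only the energies $E\asymp L^{-2}$ matter. For these we write $E+i/t'=\xi^2$, where $\im\xi\asymp L/t'$, and
\[
R_\alpha(\xi^2)=\frac i\xi\int_0^\infty e^{i\xi s}\cos\bigl(s\sqrt{H_\alpha}\bigr)\,ds .
\]
We have $|Y|\ge4r$ and $|Y|\im\xi\gtrsim t^\vt$. By finite speed of propagation, $a_k\delta_Y$ is negligible in $H^{-4}$ after a smooth cutoff to $\rho<2r$. It is polynomially bounded in $H^2$, since $k\ge3$. By interpolation, $w(E+i/t')$ is negligible in $L^2$. Thus
\begin{equation}\label{second}
\|a_K\delta_Y\|_*\lessapprox L^{3/2}t^{-3/2}.
\end{equation}

By \eqref{first} and \eqref{second}, the remainder \eqref{rem} is $\lessapprox L^{1/2}t^{-5/4}\lesssim t^{-1-\eps/4}$. Together with \eqref{explicit}, this proves the proposition once $\vt$ is small enough.
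\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
It suffices to consider large $t$, since the argument for Corollary~\ref{C:main} below covers bounded $t\ge1$. Choose $\eps>0$ so small that the errors in Proposition~\ref{P:low}, summed over $L^2\ge t^{1-\eps}$, are $O(t^{-1-\delta})$. Take $\eps'$ from Proposition~\ref{P:mid}, put $\Lambda=t^{\eps'/2}$, and take $\psi$ as in Proposition~\ref{P:high} with $M$ large. Then
\[
e^{-itH}P_{ac}=e^{-itH}\bigl(1-\psi(H/\Lambda)\bigr)\bigl(1-\one_{H\le0}\bigr)P+\sum_LU_L(t)\psi(H/\Lambda).
\]
The first term is $O(t^{-3/2})$ from $L^1$ to $L^\infty$. This follows from Proposition~\ref{P:high} and the Sobolev inequality, since $1-\psi(\lambda/\Lambda)=O(\Lambda^{-M})$ on the bounded set $\sigma(H)\cap(-\infty,0]$.

The terms with $L^2<t^{-\eps'}$ have a negligible sum, because $\psi$ decays rapidly. For $t^{-\eps'}\le L^2<t^{1-\eps}$, the operator $U_L(t)\psi(H/\Lambda)$ is an integral of $U_L(t-s)$ over $|s|\le1$ against a measure of bounded mass. By Proposition~\ref{P:mid}, these $O(\log t)$ terms contribute $O(t^{-1-\delta})$.

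For $L^2\ge t^{1-\eps}$, Corollary~\ref{C:bern} allows us to replace $\psi(H/\Lambda)$ by $1$, with total error $O(t^{-2})$. By Proposition~\ref{P:low}, these terms sum to
\[
\int_0^\infty e^{-it\lambda}\sum_{L^2\ge t^{1-\eps}}\chi(L^2\lambda)\,m(\lambda)\,d\lambda\ \Psi\otimes\Psi+O(t^{-1-\delta}).
\]
The cutoff equals $1$ near $\lambda=0$ and varies on the scale $t^{-1+\eps}$. By integration by parts, removing it changes the integral, taken in Abel's sense, by a negligible amount. Finally, \eqref{m} and
\[
\int_0^\infty e^{-it\lambda}\lambda^{iks_0}\,d\lambda=(it)^{-1}e^{\pi ks_0/2}\,\Gamma(1+iks_0)\,t^{-iks_0}
\]
show that the integral equals $t^{-1}F(\kappa^2t)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The potential of $H$ is the Fourier transform of a finite measure. As in \cite{JSS}, the Dyson series gives $\|e^{-itH}\|_{1\to\infty}\lesssim|t|^{-3}e^{C|t|}$. By the Sobolev inequality, $e^{-itH}\one_{H\le0}$ is uniformly bounded from $L^1$ to $L^\infty$. This covers bounded times.

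Since $s_0>1$ and $|\Gamma(1+iks_0)|\le1$, the terms of $F$ with $k\ne0$ add up in modulus to less than a third of the term with $k=0$. So $|F|$ is bounded above and below. As $F$ is periodic in $\log t$ and not constant, the claims for large $t>0$ follow from Theorem~\ref{T:main}. Negative times follow by complex conjugation.
\end{proof}

\end{document}
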